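# Learning functions of halfspaces on the hypercube in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we learn any Boolean function of $k$ halfspaces under the uniform distribution on $\{\pm1\}^n$ from random examples in time $\mathrm{poly}(n,1/\varepsilon)$. For an intersection of two halfspaces and $\varepsilon=1/n$, the best previous running time was $2^{\tilde O(\sqrt n)}$. The algorithm tolerates adversarial labels: for every fixed $\alpha>0$ it achieves error $(1+\alpha)\mathrm{opt}+\varepsilon$. Even for one halfspace, the best previous polynomial-time guarantee on the hypercube was $\mathrm{opt}^{\Omega(1)}+\varepsilon$. Our starting point is the Alphatron of Goel and Klivans, which we use to predict each input bit from the preceding bits.

## 1. Introduction

Let $\mathcal H_k$ be the class of functions $G(h_1,\dots,h_k)$, where $G:\{\pm1\}^k\to\{\pm1\}$ is arbitrary and each $h_j(x)=\mathrm{sign}(w_j\cdot x+\theta_j)$ is a halfspace. We assume nothing about weights or margins. For a distribution of labeled examples $(x,y)$, put
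$$\mathrm{err}(h)=\Pr[h(x)\ne y],\qquad \mathrm{opt}=\inf_{f\in\mathcal H_k}\mathrm{err}(f).$$

### Previous results

It has been open whether even an intersection of two halfspaces can be learned from uniform random examples on $\{\pm1\}^n$ in time $\mathrm{poly}(n,1/\varepsilon)$.

- Klivans, O'Donnell and Servedio [KOS] learn $\mathcal H_k$ under the uniform distribution in time $n^{O(k^2/\varepsilon^2)}$. Kane [K] obtains $n^{O(\log k/\varepsilon^2)}$ for intersections. Polynomial regression [KKMS] gives error $\mathrm{opt}+\varepsilon$ in time $n^{\mathrm{poly}(k/\varepsilon)}$.
- Gopalan, Klivans and Meka [GKM] achieve time $O((nk/\varepsilon)^{k+1})$ without noise, but they use membership queries.
- Alman, Patel and Servedio [APS] give a noiseless, distribution-free algorithm running in time $\mathrm{poly}(2^{\sqrt n(\log n)^{O(k)}},1/\varepsilon)$. They note that for $\varepsilon=1/n$ no $2^{o(n)}$ bound was previously known, even for two halfspaces under the uniform distribution.
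- For one halfspace with adversarial labels on the uniform hypercube, Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV] achieve error $O(\mathrm{opt}^{1/25})+\varepsilon$ in polynomial time.
- For log-concave marginals, Diakonikolas, Kane and Ma [DKM] achieve error $(1+\alpha)\mathrm{opt}+\varepsilon$ for $\mathcal H_k$ in time $\mathrm{poly}(n)\,2^{\mathrm{polylog}(1/\varepsilon)}$. This does not cover the hypercube.

### New results

Call a distribution $\mu$ on $\{\pm1\}^n$ **$L$-dense** if $\mu(x)\le e^L2^{-n}$ for all $x$. The uniform distribution is $0$-dense.

**Theorem 1.** For every $k\ge1$ and $\alpha\in(0,1]$ there are a constant $C$ and an algorithm with the following guarantee. It receives $\varepsilon\in(0,1/2)$, $\Delta\ge0$, and independent examples from any distribution on $\{\pm1\}^n\times\{\pm1\}$ whose $x$-marginal is $\Delta$-dense. In time $(ne^\Delta/\varepsilon)^C$ it outputs a circuit $h$ such that, with probability at least $0.99$,
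$$\mathrm{err}(h)\le(1+\alpha)\,\mathrm{opt}+\varepsilon .$$

The case $\Delta=\mathrm{opt}=0$ settles the question above. The case $k=1$, $\Delta=0$ improves the label-noise guarantee of [CKSV] to an approximation scheme. We also remove the quasi-polynomial dependence of [DKM] in the Gaussian case.

**Corollary 2.** For standard Gaussian marginals on $\mathbb R^n$ and fixed $k,\alpha$, error $(1+\alpha)\mathrm{opt}+\varepsilon$ is achievable in time $\mathrm{poly}(n/\varepsilon)$.

The learner is improper and the exponent $C$ is large. Making the exponent independent of $k$ would solve the junta problem, since $\mathcal H_k$ contains all $k$-juntas. We do not resolve the distribution-free problem.

### The approach

Alphatron [GK], building on [KKKS], fits a known monotone function of a low-degree polynomial by additive residual updates. When no update helps, the residual is nearly orthogonal to all the features.

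We apply this to the coordinates of $x$ in turn, using monomials in the earlier residuals as features. For an unknown $L$-dense distribution, this splits $x$ into two parts:

- a predicted part, whose expected squared length is $O(L)$;
- a bounded residual, whose low-degree multilinear moments nearly vanish.

We handle the first part by enumeration in time $e^{O(L)}$ and the second by polynomial approximation. Boosting only requires $L=O(\Delta+\log(n/\varepsilon))$, so this cost is polynomial.

The remaining obstacle is that a dense distribution can place much of its mass extremely close to a target hyperplane. We show how to locate all such hyperplanes.

For an affine form $\ell(x)=w\cdot x+\theta$ and a subspace $V\subseteq\mathbb R^n$, write $\|\ell\|=\|w\|_2$ and $\mathrm{dist}(\ell,V)=\mathrm{dist}(w,V)$. The span of a set of forms means the span of their linear parts. Call $\ell$ **$\delta$-heavy** if $\mu(|\ell|\le1)\ge\delta$. Scaling a form down preserves heaviness.

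Every halfspace on the cube is the sign of a nowhere-zero integer form of norm at most $N=2^{O(n\log n)}$ [MTT]. We fix this $N$ throughout.

**Theorem 3.** For every $\delta\in(0,1)$ there is a constant $C_5(\delta)$ with the following property. Let $L\ge1+\ln n$. Given samples from an $L$-dense distribution, one can list subspaces of dimension $O_\delta(L)$, in time $e^{O_\delta(L)}$, such that with high probability every $\delta$-heavy form of norm at most $N$ is within distance $C_5$ of a listed subspace.

Thus forms of possibly exponential norm are located to within constant distance.

## 2. Conventions and elementary tools

Throughout, $\mu$ is $L$-dense, $L\ge1+\ln n$, and we can sample from $\mu$. Expectations are over $\mu$ unless indicated otherwise.

An algorithm is **efficient** if it takes time $e^{O(L)}$. A list is **short** if it has length $e^{O(L)}$. A subspace is **small** if it has dimension $O(L)$. These implied constants may depend on all fixed parameters. In contrast, *the named constants $C_1,\dots,C_5$ depend only on their displayed arguments*.

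Conditioning $\mu$ on an event of probability $p$ gives an $(L+\ln(1/p))$-dense distribution, which we sample by rejection. We estimate expectations on fresh samples. There are $e^{O(L)}$ randomized steps in total, so by repetition and a union bound we assume that all succeed.

Spectral decompositions and elementary functions are needed only to accuracy $e^{-O(L)}$, and we suppress those numerical errors. Subspaces passed to linear programs will have rational spanning sets of polynomial bit length.

For a vector $c$ and $S\subseteq[n]$, write $c_S=\prod_{j\in S}c_j$. Let $\mathbb R^T$ be the coordinate subspace on $T$, and let $[z]_M$ be $z$ clipped to $[-M,M]$.

The first lemma is the usual entropy argument behind transportation inequalities and Chang's inequality.

**Lemma 4.** Let $m_j^*=\mathbb E[x_j\mid x_1,\dots,x_{j-1}]$. Then $\mathbb E\|m^*\|^2\le2L$. Moreover:

(a) $\mathrm{Var}(w\cdot x)\ge\|w\|^2/8$ on a subspace of codimension at most $20L$.

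(b) $\mathbb E(w\cdot x)^2\le4\|w\|^2$ on a subspace of codimension at most $2L$.

*Proof.* A sign with mean $m$ has relative entropy at least $m^2/2$ from a uniform sign. The chain rule gives the first claim.

The variables $x_j-m_j^*$ are martingale differences with variances $1-\mathbb E(m_j^*)^2$. For (a), require $w$ to vanish on the at most $4L$ coordinates with $\mathbb E(m_j^*)^2>1/2$. Also require it to be orthogonal to the at most $16L$ eigenvectors of $\mathbb E\,m^*m^{*\top}$ with eigenvalue above $1/8$. Then $w\cdot x$ has standard deviation at least $(1/\sqrt2-1/\sqrt8)\|w\|=\|w\|/\sqrt8$.

For (b), remove the at most $2L$ eigenvectors with eigenvalue above $1$ and use the triangle inequality. ∎

Estimate $\mathbb E\,xx^\top$ to operator-norm error $1$, and let $Z$ be spanned by the eigenvectors of the estimate with eigenvalue above $5$. By (b), $\dim Z\le2L$. With room to spare for rounding $Z$ to a rational subspace,
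$$\mathbb E(b\cdot x)^2\le9\|b\|^2\qquad\text{for all }b\perp Z.\tag{1}$$

**Lemma 5 (nets).** Fix $R,\eta>0$. Given $Q\succeq0$ with trace $O(L)$, one can efficiently list vectors of norm at most $R$ such that every $b$ with $\|b\|\le R$ has a listed $b'$ with $(b-b')^\top Q(b-b')\le\eta^2$.

*Proof.* Work in an eigenbasis. There are $D=O(L)$ eigenvalues $\lambda_j>\eta^2/(2R^2)$. Round the corresponding $b_j$ toward zero to $z_j\eta/\sqrt{2D\lambda_j}$ with $z_j\in\mathbb Z$, and set the other coordinates to zero. The error is at most $\eta^2$.

By Cauchy–Schwarz, $\sum|z_j|\le(R/\eta)\sqrt{2D\,\mathrm{tr}\,Q}=O(L)$. There are $e^{O(L)}$ such integer vectors. ∎

**Lemma 6 (covers).** Fix an integer $M\ge1$ and $\eta>0$. Let $V$ be small, and let $\mathcal A$ be the set of affine forms with linear part in $V$. There is a short list in $\mathcal A$ such that every $a\in\mathcal A$ has a listed $a'$ with
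$$\mu\big(|[a]_M-[a']_M|>1/2\big)\le\eta .$$
A list that serves all $a$ with $\|a\|\le N$, and whose members have norm at most $\sqrt nN$, can be computed efficiently.

*Proof.* The *pattern* of $a$ at $x$ is the list of truth values of $a(x)\ge t$ for $t\in\frac12\mathbb Z\cap[-M,M]$. Equal patterns imply that the clipped values differ by at most $1/2$.

The set where two forms have different patterns is a fixed Boolean combination of $O(1)$ halfspaces in dimension $O(L)$. These sets therefore have VC dimension $O(L)$. By the $\varepsilon$-net theorem [HW], with probability at least $1/2$ a sample of size $O(L)$ meets every such set of measure above $\eta$.

Enumerate the $e^{O(L)}$ assignments of patterns to this sample, and keep one form for each realizable assignment. For the algorithmic statement, use linear programming with the extra constraints $|w_j|\le N$. Taking the union of independent lists amplifies the success probability. ∎

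**Lemma 7.** Let $W$ have at most $s$ rows, and let $\Pi$ be an orthogonal projection of rank at least $s/4$. Then some row of $W$ is within distance $4\|\Pi W\|_F/\sqrt s$ of the span of the other rows.

*Proof.* Let $d_j$ be this distance for row $j$. Row $j$ of $\Pi W$ has norm at least $\Pi_{jj}d_j$, and $\sum_j\Pi_{jj}^2\ge(\mathrm{tr}\,\Pi)^2/s\ge s/16$. ∎

## 3. Alphatron on the input bits

We use the link $u(z)=[z]_1$ and perform the Alphatron update one feature at a time. Put $U(z)=zu(z)-u(z)^2/2$, so that $U'=u$. For a target $y\in\{\pm1\}$, the matching loss
$$\Phi(F)=\mathbb E[U(F(x))-yF(x)]$$
satisfies $\Phi(0)=0$ and $\Phi\ge-1/2$. Since $u$ is $1$-Lipschitz, for $\lambda>0$ we have
$$|\psi|\le1,\quad \mathbb E[(y-u(F))\psi]\ge\lambda\quad\Longrightarrow\quad\Phi(F+\lambda\psi)\le\Phi(F)-\lambda^2/2.\tag{2}$$
Starting from $F=0$, there can be at most $\lambda^{-2}$ such updates.

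**Lemma 8.** Fix $d$. In time $\mathrm{poly}(n,1/\gamma)$ one can compute functions $m_j(x_1,\dots,x_{j-1})\in[-1,1]$ such that, with $r_j=x_j-m_j$,
$$\mathbb E\|m\|^2\le8L,\qquad |\mathbb E\,r_S|\le\gamma\quad\text{for }1\le|S|\le d.$$

*Proof.* Process $j=1,\dots,n$ in order. Use target $x_j$, step size $\lambda=2^{-d}\gamma/3$, and features $\pm2^{-d}r_S$ for $S\subseteq[j-1]$ with $|S|<d$. Estimate the correlations in (2) to within $\lambda$, and update while some estimate is at least $2\lambda$. At termination set $m_j=u(F)$. Then $|\mathbb E\,r_jr_S|\le\gamma$ for all these $S$.

Since $|m_j^*|\le1$, clipping gives $(m_j-m_j^*)(F-m_j)\ge0$ pointwise. Hence
$$0\ge\Phi(F)=\mathbb E[(m_j-m_j^*)F-m_j^2/2]\ge\mathbb E[m_j^2/2-m_j^*m_j].$$
Cauchy–Schwarz gives $\mathbb E\,m_j^2\le4\mathbb E(m_j^*)^2$. Sum over $j$ and apply Lemma 4. ∎

We next approximate every character of bounded frequency by a listed phase times a low-degree polynomial in the residuals. The product in the proof is the one used in McLeish's martingale central limit theorem [M].

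**Lemma 9.** Fix $R\ge1$ and $\eta\in(0,1)$. For some constant $d$, one can efficiently compute functions $r_1,\dots,r_n$ bounded by $2$ and a short list of pairs $(\chi,T)$, where $\chi$ is a complex function of modulus one and $T\subseteq[n]$ has size $O(L)$. With
$$P_c=\sum_{|S|\le d}i^{|S|}c_Sr_S,$$
they satisfy the following.

(a) Every $b$ with $\|b\|\le R$ has a listed pair such that
$$\mathbb E\big|e^{ib\cdot x}-\chi\, e^{-\|c\|^2/2}P_c\big|\le\eta,$$
where $c$ is $b$ with the coordinates in $T$ set to zero.

(b) If $\|c\|\le R$ and $c$ vanishes on a listed $T$, then $\mathbb E|P_c|\le2e^{\|c\|^2/2}$.

(c) Every listed $\chi$ satisfies $\sum_{|S|\le d}|\mathbb E\,\chi r_S|^2\le2\cdot4^d$.

*Proof.* We will choose a large constant $M$, then a large $d$, then a small $\tau>0$. Apply Lemma 8 with degree $2d$ and $\gamma=(n+1)^{-d}$.

*Second moments.* Given $x$, draw independent signs $z_j$ with means $r_j/2$. Then $r_S=2^{|S|}\mathbb E[z_S\mid x]$. The Gram matrix of $(z_S)_{|S|\le d}$ has unit diagonal and off-diagonal entries of size at most $\gamma$, so its norm is at most $2$. By Jensen's inequality, for all complex coefficients $\beta(S)$,
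$$\mathbb E\Big|\sum_{|S|\le d}\beta(S)r_S\Big|^2\le2\sum_{|S|\le d}4^{|S|}|\beta(S)|^2 .$$
This gives (c) by duality. For $\|c\|\le R$ it also gives two bounds that do not depend on $d$:
$$\mathbb E(c\cdot r)^2\le8R^2,\qquad\mathbb E|P_c|^2\le2e^{4R^2}.\tag{3}$$

*A good event.* By estimation, find a set $J$ of size $O(L)$ containing every $j$ with $\mathbb E\,m_j^2>\tau^2$. Let $\|c\|\le R$, with $c$ vanishing on $J$, and put $Y=\sum c_j^2r_j^2\le4R^2$. Since $|r_j^2-1|\le3|m_j|$, we have $\mathbb E|Y-\|c\|^2|\le3\tau R^2$. So the event
$$E=\{|c\cdot r|\le M,\ \ |Y-\|c\|^2|\le\sqrt\tau\}$$
fails with probability at most $8R^2/M^2+3R^2\sqrt\tau$. By (3) and Cauchy–Schwarz, for large $M$ and small $\tau$,
$$\mathbb E[(1+|P_c|)\mathbf 1_{E^c}]\le\eta/4.\tag{4}$$

*Truncation.* Let $Q(\zeta)=\prod_j(1+i\zeta c_jr_j)$. Then $P_c$ is the sum of the coefficients of $Q$ of degree at most $d$. The inequality $|1+z|\le e^{\mathrm{Re}\,z+|z|^2/2}$ shows that on $E$ we have $|Q(\zeta)|\le e^{2M+8R^2}$ for $|\zeta|=2$. By Cauchy's estimate, for large $d$,
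$$|Q(1)-P_c|\le2^{-d}e^{2M+8R^2}\le\eta/4\quad\text{on }E.\tag{5}$$
On $E$ we also have $|Q(1)|\le e^{Y/2}\le\frac32e^{\|c\|^2/2}$ for small $\tau$. Together with (4) and (5), this proves (b) for every $T\supseteq J$.

Suppose in addition that $\|c\|_\infty\le\tau$. For real $t$, $\log(1+it)=it+t^2/2+O(|t|^3)$. So on $E$,
$$Q(1)=\exp\big(ic\cdot r+\|c\|^2/2+O(\sqrt\tau+\tau R^2)\big).$$
For small $\tau$, (4) and (5) now give
$$\mathbb E\big|e^{ic\cdot r}-e^{-\|c\|^2/2}P_c\big|\le3\eta/4.\tag{6}$$

*The list.* Enumerate the sets $T=J\cup T'$ with $|T'|\le R^2/\tau^2$. For each, put $v_j=x_j$ on $T$ and $v_j=m_j$ off $T$. Then $\mathbb E\|v\|^2=O(L)$. Apply Lemma 5 to an accurate estimate of $\mathbb E\,vv^\top$. This gives a short list such that every $b$ with $\|b\|\le R$ has a listed $b'$ with $\mathbb E|(b-b')\cdot v|\le\eta/4$. Output all the pairs $(e^{ib'\cdot v},T)$.

Given $b$, take $T'=\{j:|b_j|>\tau\}$. Then $b\cdot x=b\cdot v+c\cdot r$, and (a) follows from (6). ∎

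## 4. Local search for heavy forms

The next proof uses dimension reduction by the singular vectors of moment tensors, a standard technique (see [DKM]).

**Lemma 10.** Fix $R\ge1$ and $\delta\in(0,1)$. One can efficiently list small subspaces such that every $b$ with $\|b\|\le R$ and $|\mathbb E\,e^{ib\cdot x}|\ge\delta$ is within distance $\sqrt{2\ln(4/\delta)}$ of one of them.

*Proof.* Apply Lemma 9 with $\eta=\delta/4$, and consider a listed pair $(\chi,T)$. For $1\le t\le d$, define a symmetric tensor $A_t$. Its entry at distinct indices $j_1,\dots,j_t\notin T$ is $\mathbb E[\chi r_{j_1}\cdots r_{j_t}]$, and its other entries are zero. By Lemma 9(c), $\|A_t\|_F=O(1)$.

Put $\sigma=\eta/(Re^R)$. Estimate the real and imaginary parts of each $A_t$, flatten them to $n\times n^{t-1}$ matrices, and take the span of the left singular vectors with singular value above $\sigma/4$. This gives a subspace $V_0\perp\mathbb R^T$ of dimension $O(1)$. Contracting any $A_t$ with a unit vector orthogonal to $V_0$ leaves Frobenius norm at most $\sigma$. Output $V_0+\mathbb R^T$.

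Given $b$, take the pair and the vector $c$ from Lemma 9(a). Let $c'$ be the projection of $c$ onto $V_0$. Replacing $c$ by $c'$ one tensor factor at a time gives
$$|\mathbb E\,\chi P_c-\mathbb E\,\chi P_{c'}|\le\sum_{t\ge1}\frac{t\sigma R^t}{t!}\le\eta .$$
By Lemma 9(a) and (b),
$$\delta\le\eta+e^{-\|c\|^2/2}\big(\eta+2e^{\|c'\|^2/2}\big)\le\delta/2+2e^{-\|c-c'\|^2/2}.$$
Finally, $\mathrm{dist}(b,V_0+\mathbb R^T)=\|c-c'\|$. ∎

In Lemma 10 the final distance does not depend on the search radius $R$. The same holds in the next lemma, and this is what prevents errors from accumulating later.

**Lemma 11 (local search).** For $\delta,\eta\in(0,1)$ there is $C_1=C_1(\delta,\eta)\ge1$ such that the following holds for every fixed $R\ge1$. Given a small $V\supseteq Z$, one can efficiently list forms of norm at most $\sqrt nN+R+1$, with coefficients in $\frac1{n+1}\mathbb Z$. For every $\delta$-heavy $\ell$ with $\|\ell\|\le N$ and $\mathrm{dist}(\ell,V)\le R$, some listed $\ell'$ satisfies:

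(i) $\mathrm{dist}(\ell-\ell',V)\le C_1$;

(ii) $\mu\big(\min(|\ell|,|\ell'|)\le R\text{ and }|\ell-\ell'|>C_1\big)\le\eta$.

*Proof.* Put
$$\eta_0=\min(\eta/4,\delta/8),\qquad M_0=\lceil3R/\sqrt{\eta_0}\rceil,\qquad M=\lceil R\rceil+M_0+2.$$
We describe a constant number of choices, each from a short list. The algorithm tries all of them.

*The part in $V$.* Write $\ell=a+b\cdot x$, where $a$ has linear part in $V$, $b\perp V$ and $\|b\|\le R$. Choose $a'$ by Lemma 6 with parameters $M,\eta_0$. By (1), outside an event of probability $2\eta_0$,
$$|b\cdot x|\le M_0,\qquad|[a]_M-[a']_M|\le1/2.\tag{7}$$
If (7) holds and $\min(|a|,|a'|)\le M-1$, then $|a-a'|\le1/2$. So with probability at least $3\delta/4$ we have both $|a'|<M$ and $|a'+b\cdot x|\le3/2$.

Consider the $2M$ cells $\{j\le a'<j+1\}$, for integers $-M\le j<M$. Those of mass below $\delta/(8M)$ have total mass at most $\delta/4$. Hence some cell has mass at least $\delta/(8M)$ and a conditional distribution $\nu$ with
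$$\nu(|Y|\le2)\ge\delta/2,\qquad\text{where }Y=b\cdot x+j+1/2.$$
The algorithm estimates the cell masses and tries only cells of mass $\Omega(\delta/M)$. Their conditional distributions are $O(L)$-dense.

*The part orthogonal to $V$.* We have
$$\int_{-1}^1(1-|t|)e^{itY}\,dt=\Big(\frac{\sin(Y/2)}{Y/2}\Big)^2,$$
and the right side is at least $0.7$ when $|Y|\le2$. Its $\nu$-expectation is therefore at least $0.35\delta$. The range $|t|<\delta/20$ contributes at most $0.1\delta$. So some $t\in[\delta/20,1]$ has $|\mathbb E_\nu e^{itb\cdot x}|\ge\delta/4$.

Apply Lemma 10 to $\nu$. It lists a small subspace whose distance from $b$ is at most
$$\rho=(20/\delta)\sqrt{2\ln(16/\delta)}.$$
Use Lemma 5, with $Q$ the projection onto this subspace, to obtain a $1$-net of its radius-$R$ ball. Project the net onto $V^\perp$. Some resulting vector $b'$ satisfies $\|b'\|\le R$ and $\|b-b'\|\le\rho+1$.

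*The output.* Let $\ell'$ be $a'+b'\cdot x$ with coefficients rounded to $\frac1{n+1}\mathbb Z$. Rounding changes the linear part, and every value on the cube, by at most $1$. Put $C_1=2+3(\rho+1)/\sqrt{\eta_0}$. Then (i) holds.

By (1), outside an event of probability $4\eta_0$ we have (7), $|b'\cdot x|\le M_0$, and $|(b-b')\cdot x|\le C_1-2$. If also $\min(|\ell|,|\ell'|)\le R$, then $\min(|a|,|a'|)\le M-1$. Hence $|a-a'|\le1/2$ and $|\ell-\ell'|\le C_1$. This proves (ii). ∎

## 5. Forms that are small almost everywhere

Put $\eta_*=10^{-5}$.

**Lemma 12.** There is an absolute constant $C_2\ge1$ such that one can efficiently find a single small subspace within distance $C_2$ of every $(1-\eta_*)$-heavy form of norm at most $N$.

*Proof.* We first prove the following claim.

> Among any $s\ge400L$ forms that are $(1-3\eta_*)$-heavy, one is within distance $12$ of the span of the others.

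With probability at least $1/2$, a point violates at most $6\eta_*s$ of the inequalities $|\ell_j|\le1$. There are at most $e^{s/200}$ subsets of $[s]$ of size at most $6\eta_*s$. So there is a set $I$ with $|I|\ge s/2$ whose inequalities all hold on an event of probability at least $e^{-s/200}/2$. Conditioning on this event gives an $(s/100)$-dense distribution $\nu$, because $L+1+s/200\le s/100$.

Let the rows of $W$ be the linear parts of the forms in $I$, and let $\Gamma$ be the covariance matrix of these forms under $\nu$. Then $\mathrm{tr}\,\Gamma\le s$. By Lemma 4(a), the inequality $\|W^\top c\|^2\le8c^\top\Gamma c$ holds on a subspace of $\mathbb R^I$ of dimension at least $s/2-s/5$. The projection $\Pi$ onto this subspace satisfies $\|\Pi W\|_F^2\le8\,\mathrm{tr}(\Pi\Gamma\Pi)\le8s$. Lemma 7 proves the claim, since $4\sqrt8<12$.

The algorithm is a volume-exchange procedure, like the construction of barycentric spanners [AK]. Put $D=C_1(1/2,\eta_*)+1$ and $C_2=25D$. Maintain a set $B$ of $(1-3\eta_*)$-heavy forms, initially empty, and let $V=Z+\mathrm{span}\,B$. Repeat these steps.

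1. Run Lemma 11 on $V$ with parameters $1/2$, $\eta_*$ and $R=C_2$. Estimate the heaviness of each $\ell'/D$ to within $\eta_*/2$.
2. If some $\ell'/D$ has estimate at least $1-2.5\eta_*$ and distance at least $24$ from $V$, insert one such form into $B$. Otherwise return $V$.
3. While some member of $B$ is within distance $12$ of the span of the others, delete one such member.

By the claim, $|B|<400L$ after step 3, so $V$ stays small.

The linear parts of $B$ stay independent. Let $\mathrm{vol}(B)$ be the volume of their parallelepiped. The quantity $\mathrm{vol}(B)/12^{|B|}$ starts at $1$, at least doubles at each insertion, and does not decrease at a deletion. It never exceeds $(\sqrt nN+C_2+1)^n$. So there are only $\mathrm{poly}(n)$ rounds.

Suppose that some $(1-\eta_*)$-heavy $\ell$ with $\|\ell\|\le N$ has distance more than $C_2$ from the current $V$. Scale it down so that the distance equals $C_2$. Lemma 11(i) gives an $\ell'$ with $\mathrm{dist}(\ell',V)\ge24D$, and by (ii) the form $\ell'/D$ is $(1-2\eta_*)$-heavy. So the algorithm does not return in this round. ∎

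## 6. There are few essentially different heavy forms

This section is purely structural. The first lemma is an inverse Littlewood–Offord statement, proved by the Fourier method of Esseen and Halász [H].

**Lemma 13.** For every $A>0$ there is an integer $K$ with the following property. Let $s$ be a positive multiple of $4$, let $W$ be an $s\times n$ matrix with columns $W_j$, and let $\theta\in\mathbb R^s$. Suppose that for uniform $x\in\{\pm1\}^n$,
$$\Pr[\|Wx+\theta\|_\infty\le1]\ge e^{-As}.$$
Then some subspace $F\subseteq\mathbb R^s$ of dimension at most $s/4$ satisfies
$$\sum_j\min\big(1,\mathrm{dist}(W_j,F)^2\big)\le Ks.$$

*Proof.* Suppose not. Put $p=1/(Ks)$. Let $z\in\{0,\pm1\}^n$ have independent coordinates, each taking each of the values $\pm1$ with probability $p/2$. We first show that
$$\Pr[\mathrm{dist}(Wz,F)\ge1/2]\ge1/40\qquad\text{whenever }\dim F\le s/4.\tag{8}$$
Let $u_j$ be the projection of $W_j$ onto $F^\perp$. Since $p\sum\min(1,\|u_j\|^2)>1$, one of two cases holds.

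- *At least $1/(2p)$ indices have $\|u_j\|>1$.* With probability at least $1-e^{-1/2}$, one of them has $z_j\ne0$. Given the support of $z$ and all other signs, at least one of the two signs of this $z_j$ makes $\|\sum z_ju_j\|\ge1$.
- *The remaining indices satisfy $\sigma^2:=p\sum_{\|u_j\|\le1}\|u_j\|^2\ge1/2$.* Put $Y=\sum_{\|u_j\|\le1}z_ju_j$. Then $\mathbb E\|Y\|^2=\sigma^2$ and $\mathbb E\|Y\|^4\le\sigma^2+3\sigma^4\le5\sigma^4$. Paley–Zygmund gives $\Pr[\|Y\|\ge1/2]\ge1/20$. Since $Y$ is symmetric, adding the other, independent terms loses at most a factor of two.

This proves (8).

Draw $v_1,\dots,v_{s/4}$ in order. Each has the law of $Wz$ conditioned on being at distance at least $1/2$ from the span of its predecessors. For $t\in\mathbb R^s$ put $\Lambda(t)=\sum_j\sin^2(t\cdot W_j)$. Then
$$\mathbb E_z\sin^2(t\cdot Wz)=\tfrac12\Big(1-\prod_j\big(1-2p\sin^2(t\cdot W_j)\big)\Big)\le p\Lambda(t).$$
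By (8), it follows that $\mathbb E_v\sum_a\sin^2(t\cdot v_a)\le10\Lambda(t)/K$.

Now let $t$ be a standard Gaussian vector. Using $|\cos z|\le e^{-\sin^2z/2}$ and Jensen's inequality,
$$\begin{aligned}
e^{-(A+1/2)s}&\le\mathbb E_xe^{-\|Wx+\theta\|^2/2}\le\mathbb E_t\prod_j|\cos(t\cdot W_j)|\\
&\le\mathbb E_te^{-\Lambda(t)/2}\le\mathbb E_v\mathbb E_t\exp\Big(-\frac K{20}\sum_a\sin^2(t\cdot v_a)\Big).
\end{aligned}$$
Fix $v$. Given the earlier inner products, $t\cdot v_a$ is Gaussian with variance at least $1/4$, so its density modulo $\pi$ is at most $2$. The last expression is therefore at most $\kappa^{s/4}$, where
$$\kappa=2\int_0^\pi e^{-K\sin^2z/20}\,dz.$$
Since $\kappa\to0$ as $K\to\infty$, this is a contradiction for large $K$. ∎

**Lemma 14.** There is $C_3=C_3(\delta)$ such that every finite family of $\delta$-heavy forms has an $e^{-O(L)}$ fraction of its members within distance $C_3$ of one small subspace.

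*Proof.* Put $s=4\lceil L\rceil$, take $K$ from Lemma 13 with $A=1+\ln(1/\delta)$, and let $C_3=4\sqrt K$. Let $q$ be the largest fraction of the family within distance $C_3$ of a subspace of dimension at most $(K+1)s$.

Draw $\ell_1,\dots,\ell_s$ independently from the family. By Jensen's inequality,
$$\mathbb E_{\ell_1,\dots,\ell_s}\,\mu(\text{all }|\ell_a|\le1)=\mathbb E_x\big(\Pr_\ell[|\ell(x)|\le1]\big)^s\ge\delta^s.$$
So with probability at least $\delta^s/2$, the set where all $|\ell_a|\le1$ has $\mu$-measure at least $\delta^s/2$. Its uniform measure is then at least $e^{-As}$.

Fix such a draw, let the rows of $W$ be the linear parts, and take $F$ from Lemma 13. The set $T=\{j:\mathrm{dist}(W_j,F)>1\}$ has size at most $Ks$. Let $W'$ be $W$ with the columns in $T$ set to zero.

For $I\subseteq[s]$ with $|I|\ge s/2$, the projection $\Pi$ onto $F^\perp\cap\mathbb R^I$ has rank at least $s/4$ and satisfies $\|\Pi W'\|_F^2\le Ks$. By Lemma 7, some form in $I$ is within distance $C_3$ of $\mathbb R^T$ plus the span of the other forms in $I$. Remove such forms one at a time, starting from $I=[s]$. This orders the draw so that each of the last $s/2$ forms is within distance $C_3$ of $\mathbb R^T$ plus the span of its predecessors.

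For a fixed order and a fixed $T$, that event has probability at most $q^{s/2}$. A union bound gives
$$\delta^s/2\le s!\,(n+1)^{Ks}q^{s/2}.$$
Hence $q\ge\delta^2/(2s^2(n+1)^{2K})=e^{-O(L)}$. ∎

**Lemma 15.** For $\delta,\eta\in(0,1)$ there is $C_4=C_4(\delta,\eta)\ge1$ with the following property. Any sequence $g_1,g_2,\dots$ of $\delta$-heavy forms satisfying
$$\mu(|g_j|\le1,\ |g_{j'}|>C_4)>\eta\qquad\text{for all }j<j'$$
has length $e^{O(L)}$.

*Proof.* It suffices to consider finite sequences. By Lemma 14, an $e^{-O(L)}$ fraction of the forms lie within distance $C_3$ of a small subspace $V$, which we enlarge to contain $Z$. Write each of them as $a_j+b_j\cdot x$, where $a_j$ has linear part in $V$, $b_j\perp V$ and $\|b_j\|\le C_3$.

Put $M_0=\lceil6C_3/\sqrt\eta\rceil$, $M=M_0+3$ and $C_4=2M_0+2$. Take the cover from Lemma 6 with parameters $M,\eta/4$. If the sequence is longer than a suitable $e^{O(L)}$, two forms $a_j,a_{j'}$ with $j<j'$ share a cover element.

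By (1), outside an event of probability $\eta$ we then have $|b_j\cdot x|,|b_{j'}\cdot x|\le M_0$ and $|[a_j]_M-[a_{j'}]_M|\le1$. In that case
$$|g_j|\le1\ \Rightarrow\ |a_j|\le M_0+1\ \Rightarrow\ |a_{j'}|\le M_0+2\ \Rightarrow\ |g_{j'}|\le C_4.$$
This contradicts the hypothesis. ∎

## 7. Proof of Theorem 3

Choose constants in the following order:
$$\eta=10^{-6}\delta,\qquad C_1=C_1(\delta,\eta),\qquad D=C_1+1,\qquad C_4=C_4(\delta/2,\eta),$$
$$H=DC_4+C_1,\qquad C_5=HC_2,\qquad R=2C_5.$$
This is not circular, because $C_1$ does not depend on $R$.

**Algorithm.** Maintain a sequence $\mathcal G$ of forms, initially empty, and a list $\mathcal V$ of subspaces, initially $\{Z\}$. Process each member $V$ of $\mathcal V$ once, by running Lemma 11 on it with parameters $\delta,\eta,R$. For each output $\ell'$, put $g=\ell'/D$ and do the following, with all estimates accurate to within $\eta$.

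1. Discard $g$ if the estimate of $\mu(|g|\le1)$ is below $3\delta/4$.
2. Discard $g$ if, for some $g_0\in\mathcal G$, the estimate of $\mu(|g_0|\le1,\ |g|>C_4)$ is at most $2\eta$.
3. Otherwise append $g$ to $\mathcal G$. Run Lemma 12 on $\mu$ conditioned on $|g|\le1$, obtaining a subspace $V_g$. Append $Z+V_g$ to $\mathcal V$.

When every member has been processed, output $\mathcal V$.

**Running time.** Every member of $\mathcal G$ is $(\delta/2)$-heavy, and step 2 enforces the hypothesis of Lemma 15. So $\mathcal G$ and $\mathcal V$ are short. Each conditional distribution in step 3 is $(L+\ln(2/\delta))$-dense. Thus all the subspaces obey one dimension bound $O(L)$, and the algorithm is efficient.

**Correctness.** Let $\ell$ be $\delta$-heavy with $\|\ell\|\le N$. For large $j$, the form $\ell/2^j$ is within distance $C_5$ of $Z$. By induction, it suffices to show that if $\ell/2$ is within distance $C_5$ of a member of the final list, then so is $\ell$.

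Suppose then that $\mathrm{dist}(\ell,V)\le2C_5=R$ for some $V\in\mathcal V$. When $V$ is processed, Lemma 11 produces an $\ell'$ satisfying (ii). The form $g=\ell'/D$ is $(\delta-\eta)$-heavy, so it survives step 1. Whether or not it survives step 2, some $g_0\in\mathcal G$, possibly $g$ itself, satisfies
$$\mu(|g_0|\le1,\ |\ell'|>DC_4)\le3\eta.$$
Since $DC_4\le R$, another use of (ii) gives
$$\mu(|g_0|\le1,\ |\ell|>H)\le4\eta.$$
Conditioned on $|g_0|\le1$, the event $|\ell|>H$ therefore has probability at most $8\eta/\delta<\eta_*$. So $\ell/H$ is $(1-\eta_*)$-heavy for that conditional distribution. Lemma 12 gives $\mathrm{dist}(\ell,V_{g_0})\le HC_2=C_5$. ∎

Note that every listed subspace contains $Z$.

## 8. The learning algorithm

**Proposition 16 (weak learning).** Fix $k$ and $\beta\in(0,1)$. There are $\gamma=e^{-O(L)}$ in $(0,1]$ and an efficient algorithm with the following guarantee. Given labeled examples with an $L$-dense marginal, it outputs a function $q:\{\pm1\}^n\to[-1,1]$. If some $f\in\mathcal H_k$ has $\mathbb E[yf]\ge\beta$, then $\mathbb E[yq]\ge\gamma$.

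*Proof.* Put $\delta=\beta/(14k)$. Write $f=G(\mathrm{sign}\,\ell_1,\dots,\mathrm{sign}\,\ell_k)$ with nowhere-zero integer forms of norm at most $N$. Divide each $\ell_j$ by the least $t$ for which $\mu(|\ell_j|\le t)\ge\delta$. This $t$ is at least $1$. Afterwards $\ell_j$ is $\delta$-heavy, has norm at most $N$, and satisfies $\mu(|\ell_j|<1)<\delta$.

By Theorem 3, there is a listed subspace $V_j\supseteq Z$ such that $\ell_j=a_j+b_j\cdot x$, where $a_j$ has linear part in $V_j$, $b_j\perp V_j$ and $\|b_j\|\le C_5$. Put $M=\lceil3C_5/\sqrt\delta\rceil+1$. Choose $a_j'$ by Lemma 6 with parameters $M,\delta$, and set
$$\xi_j=[a_j']_M+b_j\cdot x.$$

Outside an event of probability $3\delta$,
$$|\ell_j|\ge1,\qquad|b_j\cdot x|\le M-1,\qquad|[a_j]_M-[a_j']_M|\le1/2.$$
In that case $[a_j]_M+b_j\cdot x$ has the sign of $\ell_j$ and magnitude at least $1$. Hence $\xi_j$ has the sign of $\ell_j$, and $1/2\le|\xi_j|\le2M$.

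By Fejér's theorem there is a fixed real trigonometric polynomial $\phi$, of period $8M$, with $|\phi|\le1$ everywhere and $|\phi(z)-\mathrm{sign}\,z|\le\delta$ for $1/2\le|z|\le2M$. Extend $G$ multilinearly. The extension is $1$-Lipschitz in each coordinate on $[-1,1]^k$, so $\tilde f=G(\phi(\xi_1),\dots,\phi(\xi_k))$ satisfies
$$\mathbb E|\tilde f-f|\le7k\delta=\beta/2,\qquad\text{and hence}\qquad\mathbb E[y\tilde f]\ge\beta/2.$$

Expand $\tilde f$ into $O(1)$ exponentials with coefficients of size $O(1)$. For some $(t_1,\dots,t_k)$ in a fixed finite set and some constant $c_0\in(0,1)$,
$$|\mathbb E[y\chi_0e^{ib\cdot x}]|\ge c_0,\qquad\text{where }\chi_0=e^{i\sum_jt_j[a_j']_M},\quad b=\sum_jt_jb_j.$$
Here $\|b\|=O(1)$, and $\chi_0$ belongs to a short, efficiently computable list.

Apply Lemma 9(a) with $\eta=c_0/2$. For a listed $\chi$, it gives $|\mathbb E[y\chi_0\chi P_c]|\ge c_0/2$. The polynomial $P_c$ has at most $(n+1)^d$ terms, with coefficients of size $O(1)$. So some $S$ with $|S|\le d$ has
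$$|\mathbb E[y\chi_0\chi r_S]|=\Omega(n^{-d}).$$
The algorithm enumerates the real and imaginary parts of all functions $\pm2^{-d}\chi_0\chi r_S$, estimates their correlations with $y$, and returns the best. ∎

### Proof of Theorem 1

We run the update (2) once more, now with the label as target. This is a form of agnostic boosting [KK, F]. The reduction of a $(1+\alpha)$-approximation to weak learning on conditioned marginals also appears in [DKM].

Put $L=\Delta+1+\ln(2n/\varepsilon)$. Take $\gamma$ from Proposition 16 with $\beta=\alpha/2$, and let $\lambda=\gamma\varepsilon/6$. For the current $F$, initially $0$, define
$$h=\mathrm{sign}\,F,\qquad\omega(x,y)=\frac{1-y\,u(F(x))}{1+|u(F(x))|}\in[0,1],$$
with $\mathrm{sign}\,0=1$. Since $\omega=1$ whenever $y\ne h(x)$, we have for every Boolean $f$
$$\mathrm{err}(h)\le\mathbb E\omega,\qquad\mathbb E[\omega y(-h)]=2\,\mathrm{err}(h)-\mathbb E\omega,\qquad\mathbb E[\omega yf]\ge\mathbb E\omega-2\,\mathrm{err}(f).\tag{9}$$

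Repeat the following steps.

1. Estimate $\mathbb E\omega$ to within $\varepsilon/4$. If the estimate is at most $3\varepsilon/4$, return $h$.
2. Otherwise $\mathbb E\omega\ge\varepsilon/2$, so the example distribution reweighted by $\omega$ has an $L$-dense marginal. Run Proposition 16 on it, using rejection sampling, and obtain $q$.
3. For $q'\in\{q,-h\}$, estimate $\mathbb E[\omega yq']$ to within $\lambda$. If both estimates are below $2\lambda$, return $h$. Otherwise take a $q'$ with estimate at least $2\lambda$ and set
$$F\leftarrow F+\lambda\psi,\qquad\psi=\frac{q'}{1+|u(F)|}.$$

Since $(y-u(F))\psi=\omega yq'$, inequality (2) bounds the number of updates by $\lambda^{-2}=e^{O(L)}$. The function $F$ is evaluated by replaying the updates in order. So the running time and the size of the hypothesis are $e^{O(L)}=(ne^\Delta/\varepsilon)^{O(1)}$.

If step 1 returns, then $\mathrm{err}(h)\le\mathbb E\omega\le\varepsilon$.

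If step 3 returns, then $\mathbb E[\omega yq]<3\lambda\le\gamma\,\mathbb E\omega$. By Proposition 16, every $f\in\mathcal H_k$ must have $\mathbb E[\omega yf]<(\alpha/2)\mathbb E\omega$. Taking an optimal $f$ in (9) gives
$$\mathbb E\omega\le\frac{2\,\mathrm{opt}}{1-\alpha/2}\le2(1+\alpha)\,\mathrm{opt}.$$
Also $2\,\mathrm{err}(h)-\mathbb E\omega<3\lambda<\varepsilon$. Hence $\mathrm{err}(h)\le(1+\alpha)\mathrm{opt}+\varepsilon$. ∎

### Proof of Corollary 2

Map each Gaussian coordinate $z_j$, by the quantile coupling, to a variable $S_j$ distributed as a sum of $t$ uniform signs. Encode $S_j$ as a string of $t$ signs with that sum, permuted uniformly at random. The resulting $nt$ bits are exactly uniform.

The errors $e_j=z_j-S_j/\sqrt t$ are independent and centered. The $L^1$ Berry–Esseen theorem gives $\mathbb E|e_j|=O(t^{-1/2})$. Since $\mathbb E\,e_j^4=O(1)$, Hölder's inequality gives $\mathbb E\,e_j^2=O(t^{-1/3})$. So $\mathbb E(w\cdot e)^2=O(t^{-1/3})$ for every unit vector $w$.

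By Chebyshev's inequality and Gaussian anticoncentration, replacing $z$ by $S/\sqrt t$ changes the value of any halfspace with probability $O(t^{-1/9})$. A halfspace in $S$ is a halfspace in the bits. So for a suitable $t=O((k/\varepsilon)^9)$, the encoded problem has optimum at most $\mathrm{opt}+\varepsilon$.

Apply Theorem 1 and compose its output with the encoding. The error, averaged over the permutations, is at most $(1+\alpha)\mathrm{opt}+O(\varepsilon)$. By Markov's inequality, a random choice of permutations has error at most this average plus $\varepsilon$ with probability at least $\varepsilon/2$. Try $O(1/\varepsilon)$ choices, select the best on fresh examples, and rescale $\varepsilon$. ∎
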